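\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{cite}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}

\title{Vanishing Viscosity Limit of the One-Dimensional Isothermal Compressible Navier-Stokes Equations with Large Initial Data and Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the one-dimensional isothermal Navier-Stokes equations converge strongly, along a subsequence, to a global entropy solution of the isothermal Euler equations as the viscosity tends to zero.
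The viscosity is $\ep\rho^\alpha$ with $0\le\alpha\le1$, so constant viscosity is included.
The limiting data may be arbitrarily large and may contain vacuum, and no bound on their variation is required.
This covers the endpoint $\gamma=1$, which lies outside the theorem of Chen and Perepelitsa for the pressure $\rho^\gamma$.
The main step is a pointwise entropy inequality that couples the velocity with the effective velocity and yields exponential moments of both, uniformly in the viscosity.
The resulting Young measures, whose supports are not known to be bounded, are reduced by means of Loewner's theorem.
\end{abstract}

\section{Introduction and main results}

The isothermal motion of a viscous gas on the line is governed by
\begin{equation}\label{ns}
\begin{cases}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2+\rho)_x=\ep(\rho^\alpha u_x)_x,
\end{cases}
\qquad x\in\R,\ t>0.
\end{equation}
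Here $\rho$ is the density and $u$ the velocity. The sound speed has been normalized to one, so the pressure is $P=\rho$. The parameters satisfy
\begin{equation}\label{par}
0<\ep\le1,\qquad 0\le\alpha\le1 .
\end{equation}
The value $\alpha=0$ gives the classical Navier-Stokes equations, and $\alpha=1$ gives a constant kinematic viscosity. We prescribe
\begin{equation}\label{id}
(\rho,u)(x,0)=(\rho_0^\ep,u_0^\ep)(x).
\end{equation}
Setting $\ep=0$ leads formally to the isothermal Euler equations
\begin{equation}\label{eu}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho)_x=0 .
\end{equation}
Our concern is to justify this limit for large data and for all time, after shocks have formed.

For $P=\rho^\gamma$ with $\gamma>1$, bounded entropy solutions of the Euler equations were constructed by DiPerna \cite{Di}, Ding-Chen-Luo \cite{DCL}, Lions-Perthame-Tadmor \cite{LPT} and Lions-Perthame-Souganidis \cite{LPS}, using compensated compactness \cite{Ta}.
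For $\gamma=1$, Nishida \cite{Ni} treated large data of bounded variation away from vacuum. Huang-Wang \cite{HW} and LeFloch-Shelukhin \cite{LS} later treated bounded data with vacuum.
These constructions use difference schemes or artificial viscosity. They depend on uniform pointwise or $BV$ bounds, which are not known for large Navier-Stokes flows.

For the physical viscosity, Hoff-Liu \cite{HL} studied the limit for shock data.
The problem for general large data was solved by Chen-Perepelitsa \cite{CP} for constant viscosity and every $\gamma>1$.
Huang-Pan-Wang-Wang-Zhai \cite{HPWWZ} extended this to a range of density-dependent viscosities, again for $\gamma>1$.
Schrecker-Schulz \cite{SS1,SS2} reached pressure laws that are linear, or asymptotically linear, at high density. Their pressure must still behave like $\rho^\gamma$ with $\gamma>1$ near vacuum.
Relative entropy methods apply to particular classes of limits, such as Riemann shocks \cite{KV,EEKO} and solutions of small variation \cite{CKV}.
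To the best of our knowledge, the limit from \eqref{ns} to \eqref{eu} for general large data has remained open for every $\alpha$.

Our approach comes from the regularity theory of viscous flows.
The effective velocity, which goes back to Kanel \cite{Ka} and Bresch-Desjardins \cite{BD}, satisfies an equation without a viscous term.
In their study of large spherically symmetric flows, Lei-Liang \cite{LL} control it jointly with the velocity. They combine the two moment identities so that the pressure enters through the product of the difference of the two velocities with the difference of their images under an increasing function. This product has a sign.
Related joint estimates are found in Gu-Huang \cite{GH} and Huang-Meng \cite{HM}.
In those works the viscosity is fixed. We show that this coupling, applied to the entropies of \eqref{eu}, leads to bounds independent of $\ep$ which settle the isothermal limit.

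We begin with some notation. For a solution of \eqref{ns} with positive density, the kinematic viscosity and the effective velocity are
\begin{equation}\label{tw}
\tau\triangleq\ep\rho^{\alpha-1},\qquad w\triangleq u+\tau(\log\rho)_x .
\end{equation}
Their initial values are denoted by $\tau_0^\ep$ and $w_0^\ep$.
For $k\in\R$, let $s=s(k)\ge0$ solve $s(1+s)=k^2$, and set
\begin{equation}\label{ent}
\theta_k\triangleq\frac{k}{1+s},\qquad
\eta_k\triangleq\rho^{1+s}e^{ku},\qquad q_k\triangleq(u+\theta_k)\eta_k .
\end{equation}
These are the entropy pairs of \eqref{eu} used in \cite{HW}. The energy and its flux are
\[
\eta^*\triangleq\tfrac12\rho u^2+\rho\log\rho,\qquad q^*\triangleq u(\eta^*+\rho).
\]
On the vacuum set we put $u=0$, and all these functions are taken to be zero.

The following assumptions on \eqref{id} are in force throughout.
For each $\ep$ the data are smooth and $\rho_0^\ep>0$. They are either periodic, or constant near $+\infty$ and near $-\infty$, with possibly different end states.
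Moreover, for some $\lambda\in(0,1]$ and $M\ge1$ independent of $\ep$,
\begin{equation}\label{h1}
\sup_{x_0\in\R}\int_{x_0}^{x_0+1}(\rho_0^\ep)^{1+\lambda}\big(e^{\lambda|u_0^\ep|}+e^{\lambda|w_0^\ep|}\big)dx\le M,
\end{equation}
\begin{equation}\label{h2}
\tau_0^\ep\le M,\qquad \tau_0^\ep\,\partial_xu_0^\ep\le1,\qquad \tau_0^\ep\,\partial_xw_0^\ep\le\tfrac12 .
\end{equation}

\begin{definition}\label{def}
A pair $(\rho,u)$ with $\rho\ge0$ is an entropy solution of \eqref{eu} with data $(\rho_0,u_0)$ if $\rho$, $\rho u^2$, $\eta^*$, $q^*$ belong to $L^1_\loc(\R\times[0,\infty))$ and the following holds.
For every $\varphi\in C_c^\infty(\R\times[0,\infty))$,
\begin{gather*}
\iint(\rho\varphi_t+\rho u\varphi_x)\,dxdt+\int\rho_0\varphi(x,0)\,dx=0,\\
\iint\big(\rho u\varphi_t+(\rho u^2+\rho)\varphi_x\big)dxdt+\int\rho_0u_0\varphi(x,0)\,dx=0,
\end{gather*}
and, if $\varphi\ge0$,
\[
\iint(\eta^*\varphi_t+q^*\varphi_x)\,dxdt+\int\eta^*(\rho_0,u_0)\varphi(x,0)\,dx\ge0 .
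\]
\end{definition}

The first theorem provides the uniform estimates.

\begin{theorem}\label{th1}
Assume \eqref{par}, \eqref{h1} and \eqref{h2}. Then \eqref{ns}, \eqref{id} has a global smooth solution $(\rho^\ep,u^\ep)$ with $\rho^\ep>0$.
There is $\sigma_0>0$, depending only on $\lambda$, such that for all $T>0$ and $x_0\in\R$,
\begin{equation}\label{main}
\begin{aligned}
&\sup_{0\le t\le T}\int_{x_0}^{x_0+1}(\rho^\ep)^{1+\sigma_0}e^{\sigma_0(|u^\ep|+|w^\ep|)}dx\\
&\qquad+\int_0^T\!\!\int_{x_0}^{x_0+1}(\rho^\ep)^{2+\sigma_0}e^{\sigma_0|u^\ep|}dxdt\le C,
\end{aligned}
\end{equation}
where $C$ depends only on $\lambda$, $M$ and $T$.
\end{theorem}

The second theorem is the main result.

\begin{theorem}\label{th2}
Fix $\alpha\in[0,1]$. In addition to \eqref{h1} and \eqref{h2}, assume that
\begin{equation}\label{h3}
(\rho_0^\ep,\rho_0^\ep u_0^\ep)\to(\rho_0,\rho_0u_0)\quad\text{in }L^1_\loc(\R)\text{ as }\ep\to0 .
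\end{equation}
Then every sequence $\ep\to0$ has a subsequence along which
\[
\big(\rho^\ep,\rho^\ep u^\ep,\rho^\ep(u^\ep)^2\big)\to(\rho,\rho u,\rho u^2)\quad\text{strongly in }L^2_\loc(\R\times[0,\infty)),
\]
where $(\rho,u)$ is an entropy solution of \eqref{eu} with data $(\rho_0,u_0)$.
Moreover, there is $k_*>0$, depending only on $\lambda$, such that
\begin{equation}\label{eik}
\partial_t\eta_k+\partial_xq_k\le0\quad\text{in the sense of distributions on }\R\times(0,\infty)
\end{equation}
for all $|k|\le k_*$.
\end{theorem}

The third theorem describes the Euler data that can be reached.

\begin{theorem}\label{th3}
Fix $\alpha\in[0,1]$. Let $\rho_0\ge0$ and $u_0$ be measurable, and suppose that for some $\lambda\in(0,1]$,
\begin{equation}\label{h0}
\sup_{x_0\in\R}\int_{x_0}^{x_0+1}\rho_0^{1+\lambda}e^{\lambda|u_0|}dx<\infty .
\end{equation}
Then \eqref{eu} has a global entropy solution with data $(\rho_0,u_0)$ which is a strong limit of smooth solutions of \eqref{ns}.
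\end{theorem}

\begin{remark}
Conditions \eqref{h1} and \eqref{h2} impose no smallness.
They hold for all small $\ep$ if the data are smooth, of the type described above, and independent of $\ep$.
They also hold for bounded data with density away from zero, such as arbitrary non-vacuum Riemann data, after mollification at scale $\sqrt\ep$.
Condition \eqref{h0} contains the class
\[
0\le\rho_0\le C,\qquad |\rho_0u_0|\le C\rho_0(1+|\log\rho_0|)
\]
treated by artificial viscosity in \cite{HW,LS}. It also allows unbounded densities.
\end{remark}

\begin{remark}
As in \cite{CP}, convergence is obtained along subsequences, and uniqueness is not asserted.
We do not prove \eqref{eik} for large $|k|$, nor that the limit is bounded when the data are.
Unlike \cite{CP}, we need an exponential moment of the initial velocity. On the other hand, we need no uniform bound on the total energy.
\end{remark}

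Let us describe the difficulty and the way around it.
For $\gamma>1$ there is a large family of entropies whose production is controlled by the energy and the Bresch-Desjardins dissipation, and this is the basis of \cite{CP}.
The production of $\eta_k$ instead carries the weight $\rho^se^{ku}$, which these dissipations do not control.

Put $a=\tau u_x$ and $\xi=k(w-u)$. Following the idea of \cite{LL}, we combine the identities for $\eta_k(\rho,u)$ and $\eta_k(\rho,w)$. Up to an $x$-derivative, the time derivative of their sum is
\begin{equation}\label{naive}
-\frac{\eta_k}{\tau}\Big[k^2a^2+\xi(e^\xi-1)+sa\big(\xi+e^\xi-1\big)\Big].
\end{equation}
The middle term comes from the pressure and is nonnegative by monotonicity.
Since $s\le k^2$, the last term is absorbed when $k$ is small and $|\xi|\le1$. This fails for large $|\xi|$, a range that occurs inside strong shocks.

To handle that range we use the one-sided bounds $\tau u_x\le1$ and $\tau w_x\le1$. Bounds of this kind are due to Constantin-Drivas-Nguyen-Pasqualotto \cite{CDNP} and Burtea-Haspot \cite{BH}, who used them to exclude vacuum.
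The first bound takes care of $\xi<-1$.
For $\xi>1$ we evaluate the entropy at the mean velocity $(u+w)/2$; intermediate velocities also occur in the $\kappa$-entropy of \cite{BDZ}.
We then add a third entropy, in which the density is replaced by a function of the effective pressure of \cite{BH}.
If $w_x$ is not too negative, the decay of the third entropy absorbs the bad term. Otherwise a term containing $w_x$, produced by the mean velocity, does so.
The outcome is the pointwise inequality of Proposition \ref{key}.

This gives Tartar's commutation relation only for small $|k|$, and with no bound on the Riemann invariants.
Continuation in the entropy parameter was used for bounded solutions in \cite{HW}.
Here we observe that the relation makes a certain Loewner kernel positive semidefinite.
Loewner's theorem then supplies both the continuation and the missing integrability, and it forces the Young measure to be trivial.

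Section 2 lists the results quoted from the literature. The one-sided bounds are derived in Section 3 and the entropy inequality in Section 4.
Sections 5 and 6 contain the uniform estimates and the compactness argument.
The theorems are proved in Section 7, and approximate data are built in Section 8.

\section{Preliminaries}

We need the standard local theory for \eqref{ns}; see \cite{Ka,MV,CDNP}.

\begin{lemma}\label{loc}
Fix $\ep>0$. Let the data \eqref{id} be smooth with $\rho_0^\ep>0$, and either periodic or constant near $\pm\infty$.
There is a maximal time $T^*\in(0,\infty]$ and a solution such that, for all $T<T^*$ and $j\ge0$,
\[
(\rho-\rho_0^\ep,u-u_0^\ep)\in C([0,T];H^j),\qquad \inf_{\R\times[0,T]}\rho>0 .
\]
In the periodic case $H^j$ is taken over a period. If $T^*<\infty$, then $\|\rho\|_{L^\infty}+\|\rho^{-1}\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{lemma}

The particular pressure law plays no role in the last assertion.
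While $\rho$ stays in a compact subset of $(0,\infty)$, the energy estimate and the equation for $w$ in \eqref{eqs} below bound $\rho-\rho_0^\ep$, $u-u_0^\ep$ and $\rho_x$ in $L^\infty_tL^2_x$.
Testing the velocity equation with $u_{xx}$ then bounds $u_x$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and higher derivatives follow by induction.

The next statement is a special case of the div-curl lemma of Conti-Dolzmann-M\"uller \cite{CDM}. We write $W^{-1,1}$ for the dual of $W_0^{1,\infty}$.

\begin{lemma}\label{dc}
Let $O\subset\R^2$ be a bounded open rectangle and $p>2$. For $i=1,2$, suppose that $(f_i^n,g_i^n)\rightharpoonup(f_i,g_i)$ in $L^p(O)$ and that $\partial_tf_i^n+\partial_xg_i^n$ is precompact in $W^{-1,1}(O)$. Then
\[
f_1^ng_2^n-f_2^ng_1^n\rightharpoonup f_1g_2-f_2g_1\quad\text{in }L^1(O).
\]
\end{lemma}

Finally we state Loewner's theorem, combined with the integral representation of Pick functions; see \cite{Lo,Do}.

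\begin{lemma}\label{low}
Let $I$ be an open interval and $h\in C^1(I;\R)$. Set
\[
L(\theta,\theta')=\frac{h(\theta)-h(\theta')}{\theta-\theta'},\qquad L(\theta,\theta)=h'(\theta).
\]
Suppose that the matrix $(L(\theta_i,\theta_j))$ is positive semidefinite for every finite set of points in $I$.
Then there are $\mu_0\ge0$ and a nonnegative Borel measure $\mu$ on $\R\setminus I$, with $\int(1+y^2)^{-1}d\mu<\infty$, such that
\[
L(\theta,\theta')=\mu_0+\int\frac{d\mu(y)}{(y-\theta)(y-\theta')},\qquad\theta,\theta'\in I .
\]
\end{lemma}

\section{Effective velocity and basic a priori estimates}

In Sections 3--5, $(\rho,u)$ is the solution given by Lemma \ref{loc}, and the index $\ep$ is omitted. We write $D_t=\partial_t+u\partial_x$ and
\[
\ell\triangleq\log\rho,\qquad g\triangleq w-u=\tau\ell_x,\qquad a\triangleq\tau u_x,\qquad b\triangleq\tau w_x .
\]

\begin{lemma}\label{l31}
The following identities hold:
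\begin{equation}\label{eqs}
\begin{gathered}
\tau D_t\ell=-a,\qquad D_t\tau=(1-\alpha)a,\\
\rho D_tu=-\big(\rho(1-a)\big)_x,\qquad \tau D_tw=-g,
\end{gathered}
\end{equation}
\begin{equation}\label{eqb}
\tau D_tb=a(1-\alpha b)-b-(1-\alpha)g^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first three identities follow directly from \eqref{ns}. With $\mathcal M(\rho)=\int_1^\rho r^{\alpha-1}dr$ we have
\begin{equation}\label{gm}
\rho g=\ep\mathcal M(\rho)_x,\qquad D_t\mathcal M(\rho)=-\rho^\alpha u_x .
\end{equation}
Since $D_t$ commutes with $\rho^{-1}\partial_x$, this gives $\rho D_tg=-(\rho a)_x$. Adding the velocity equation, we get $D_tw=-\ell_x$.

Consequently $D_tw_x=-u_xw_x-\ell_{xx}$. Differentiating $g=\tau\ell_x$ gives $\tau^2\ell_{xx}=b-a+(1-\alpha)g^2$. Hence
\[
\tau D_tb=(D_t\tau)b+\tau^2D_tw_x=(1-\alpha)ab-ab-b+a-(1-\alpha)g^2,
\]
which is \eqref{eqb}.
\end{proof}

The first two bounds below are the isothermal forms of estimates in \cite{CDNP,BH}.

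\begin{lemma}\label{l32}
Under \eqref{h2}, for $0\le t<T^*$,
\begin{equation}\label{one}
a\le1,\qquad b\le\frac1{1+\alpha},\qquad \tau\le M+t .
\end{equation}
Moreover, the function $z\triangleq\int_0^b(1-\alpha r)^{-1}dr$ satisfies
\begin{equation}\label{z}
b\le z\le1,\qquad \tau D_t(\ell+z)\le-z .
\end{equation}
\end{lemma}

\begin{proof}
The stress $\Sigma=\ep\rho^\alpha u_x-\rho=\rho(a-1)$ satisfies $D_tu=\Sigma_x/\rho$. Therefore
\[
D_t\Sigma-\ep\rho^\alpha(\Sigma_x/\rho)_x+u_x\Sigma=-\alpha\ep\rho^\alpha u_x^2\le0 .
\]
For $T<T^*$, both $\Sigma$ and the coefficients are bounded on $\R\times[0,T]$, and $\Sigma\le0$ initially.
The maximum principle yields $a\le1$. The bound on $\tau$ then follows from \eqref{eqs}.

By \eqref{eqb}, the function $y=b-(1+\alpha)^{-1}$ satisfies
\[
\tau D_ty+(1+\alpha a)y=-\frac{1-a}{1+\alpha}-(1-\alpha)g^2\le0 .
\]
It is nonpositive initially, so it remains nonpositive along each particle path.

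In particular $1-\alpha b\ge\frac12$. For either sign of $b$, the monotonicity of the integrand defining $z$ gives
\[
b\le z\le\frac{b}{1-\alpha b}\le1 .
\]
Finally, \eqref{eqs} and \eqref{eqb} give
\[
\tau D_t(\ell+z)=-\frac{b+(1-\alpha)g^2}{1-\alpha b}\le-z .\qedhere
\]
\end{proof}

\section{A coupled entropy inequality}

Set $\delta=\frac18$ and define
\[
\psi(\xi)=e^{(\xi-1)_+/2},\qquad
\phi(\xi)=\begin{cases}1+e^{\xi-1},&\xi\le1,\\ 2\psi(\xi),&\xi\ge1,\end{cases}
\]
\[
F(\xi)=\begin{cases}e^{-1}+\delta e^\xi,&\xi\le0,\\ e^{-1}+\delta(1+\xi),&\xi\ge0.\end{cases}
\]
Then $\phi,F\in C^1(\R)$ and $\psi$ is locally Lipschitz; we put $\psi'(1)=0$. Moreover,
\begin{equation}\label{prop}
\phi-\phi'=\psi,\qquad \psi-\psi'\ge\tfrac12\psi,\qquad \phi\ge\max\{1,e^{\xi/2}\},\qquad F'>0 .
\end{equation}
For $k\in\R$ we introduce
\begin{equation}\label{xz}
\xi\triangleq kg,\qquad \zeta\triangleq\xi+sz,
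\end{equation}
and the modified entropy pair
\begin{equation}\label{HQ}
\begin{aligned}
H_k&\triangleq\eta_k\big(\phi(\xi)+\delta e^\zeta\big),\\
Q_k&\triangleq uH_k+k\eta_k\psi(\xi)(1-a)+\theta_k\eta_k\big(F(\xi)-s\big).
\end{aligned}
\end{equation}
When $a=\xi=\zeta=0$, this pair equals $C_0(\eta_k,q_k)$, where $C_0=1+e^{-1}+\delta$.
The dissipation will be measured by
\[
J_k\triangleq k^2\psi(\xi)a^2+d(\xi)+\omega(\zeta),
\]
where
\[
d(\xi)=\psi(\xi)\min\{\xi^2,|\xi|\},\qquad
\omega(\zeta)=\begin{cases}(1-e^\zeta)^2,&\zeta\le0,\\ \zeta(e^\zeta-1),&\zeta\ge0.\end{cases}
\]
Put
\[
m(\xi)\triangleq\phi'-F+F'=\phi'(\xi)-\phi'(0)-\delta\xi_+ .
\]
The monotone terms of the computation are collected in the next lemma.

\begin{lemma}\label{l41}
For all $\xi,\zeta\in\R$,
\[
S\triangleq\xi m(\xi)+\zeta\big(\delta e^\zeta-F'(\xi)\big)\ge\tfrac1{16}\big(d(\xi)+\omega(\zeta)\big).
\]
\end{lemma}

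\begin{proof}
Let $\xi\ge0$. Since $\phi''\ge e^{-1}>2\delta$ a.e.\ on $(0,\infty)$,
\[
m(\xi)\ge\tfrac12\big(\phi'(\xi)-\phi'(0)\big)\ge\tfrac1{2e}\psi(\xi)\min\{\xi,1\}.
\]
Also $F'(\xi)=\delta$ and $\zeta(e^\zeta-1)\ge\omega(\zeta)$. This proves the lemma for $\xi\ge0$.

Let $\xi\le0$, so that
\[
S=e^{-1}\xi(e^\xi-1)-\delta\zeta(e^\xi-e^\zeta).
\]
We claim that
\begin{equation}\label{el}
\zeta(e^\xi-e^\zeta)\le\xi(e^\xi-1)-\tfrac12\omega(\zeta).
\end{equation}
For $\zeta\ge0$ the left side is at most $-\omega(\zeta)$.
For $\zeta<0$ put $p=1-e^\xi\le|\xi|$ and $r=1-e^\zeta\le|\zeta|$. The left side is then $|\zeta|(p-r)$.
If $\zeta\ge\xi$, it is at most $|\xi|p-r^2$. If $\zeta<\xi$, it is at most $r(p-r)\le\frac12(p^2-r^2)$.
Thus \eqref{el} holds. It remains to use $\xi(e^\xi-1)\ge(1-e^{-1})d(\xi)$ and $(e^{-1}-\delta)(1-e^{-1})\ge\frac1{16}$.
\end{proof}

\begin{proposition}\label{key}
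There is an absolute constant $k_0\in(0,\frac14]$ such that, under \eqref{par} and \eqref{h2}, for all $|k|\le k_0$,
\begin{equation}\label{keyi}
\D_k\triangleq-\big(\partial_tH_k+\partial_xQ_k\big)\ge\frac{\eta_kJ_k}{32\,\tau}\quad\text{a.e. in }\R\times(0,T^*).
\end{equation}
\end{proposition}

\begin{proof}
The functions $H_k$ and $Q_k$ are locally Lipschitz, so it suffices to compute almost everywhere. We write $\eta=\eta_k$, and $C$ denotes absolute constants.

\smallskip
\noindent\textit{Step 1. Computation of the production.}
The continuity equation gives $\partial_tH_k+\partial_x(uH_k)=\rho D_t(H_k/\rho)$, and
\[
H_k/\rho=\rho^se^{ku}\phi\big(k(w-u)\big)+\delta e^{s(\ell+z)+kw}.
\]
By \eqref{eqs}, \eqref{z} and $\phi-\phi'=\psi$,
\begin{equation}\label{s1}
\frac{\tau}{\eta}\,\rho D_t(H_k/\rho)\le-sa\phi-\xi\phi'+k\psi\,\tau D_tu-\delta\zeta e^\zeta .
\end{equation}
We have $\tau\ell_x=g$ and $\tau\xi_x=k(b-a)$. Write $\eta\psi(1-a)=\rho^se^{ku}\psi\cdot\rho(1-a)$ and use the velocity equation in \eqref{eqs}. This gives
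\begin{equation}\label{s2}
\begin{aligned}
\frac{\tau}{\eta}\,\partial_x\big(k\eta\psi(1-a)\big)={}&-k\psi\,\tau D_tu\\
&+(1-a)\big[s\xi\psi+k^2(\psi-\psi')a+k^2\psi'b\big].
\end{aligned}
\end{equation}
Since $(1+s)\theta_k=k$ and $k\theta_k=s$,
\begin{equation}\label{s3}
\frac{\tau}{\eta}\,\partial_x\big(\theta_k\eta(F-s)\big)=(\xi+sa)(F-s)+sF'(b-a).
\end{equation}
By \eqref{z}, $sF'b\le sF'z=F'(\zeta-\xi)$. Adding \eqref{s1}--\eqref{s3} and using $k^2=s(1+s)$, we find
\begin{equation}\label{s4}
-\frac{\tau}{\eta}\D_k\le-k^2(\psi-\psi')a^2-S+E,
\end{equation}
where
\begin{gather*}
E=k^2\psi'b(1-a)+saR+s\xi(\psi-1),\\
R=-\xi\psi-m+s(\psi-1)-(1+s)\psi' .
\end{gather*}
Note that $|R|\le C|\xi|\psi$ for all $\xi$, and that $R\ge0$ for $\xi\le0$.

\smallskip
\noindent\textit{Step 2. Estimate of the error.}
We claim that for small $|k|$,
\begin{equation}\label{s5}
E\le\tfrac14k^2\psi a^2+Ck^2\big(d(\xi)+\omega(\zeta)\big).
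\end{equation}
Recall that $s\le k^2$, $a\le1$ and $b\le1$.

\textit{Case 1: $|\xi|\le1$.}
Here $E=saR\le Ck^2|a||\xi|$, and Young's inequality gives \eqref{s5}.

\textit{Case 2: $\xi<-1$.}
Here $R\ge0$, so $E=saR\le sR\le Ck^2d(\xi)$.

\textit{Case 3: $\xi>1$ and $\zeta\ge\frac34\xi$.}
Now $\psi'=\frac12\psi$ and $b(1-a)\le1+|a|$, so
\[
E\le Ck^2\xi\psi(1+|a|)\le\tfrac14k^2\psi a^2+Ck^2\xi^2\psi .
\]
Moreover, $\xi^2\psi\le C\xi(e^{3\xi/4}-1)\le C\omega(\zeta)$.

\textit{Case 4: $\xi>1$ and $\zeta<\frac34\xi$.}
By \eqref{z}, $sb\le sz=\zeta-\xi<-\frac14\xi$. Hence $k^2b=(1+s)sb\le-\frac14\xi$.
Using $d(\xi)=\xi\psi$ and $|a|\le1+(1-a)$, we get
\[
E\le\big(-\tfrac18+Ck^2\big)d(\xi)(1-a)+Ck^2d(\xi)\le Ck^2d(\xi),
\]
provided that $Ck^2\le\frac18$.

This proves \eqref{s5}. Inserting \eqref{prop}, \eqref{s5} and Lemma \ref{l41} into \eqref{s4}, we obtain \eqref{keyi} when $k_0$ is small enough.
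\end{proof}

\section{Estimates uniform in the viscosity}

Fix $T>0$. All estimates below hold on $[0,T']$ for every $T'\le T$ with $T'<T^*$.
Unless stated otherwise, $C$ depends only on $\lambda$, $M$ and $T$. Set
\[
k_1\triangleq\min\{k_0,\lambda/2\}.
\]
The flux $Q_k$ contains the term $uH_k$, which is not bounded by a multiple of $H_k$. To localize in space, we let $k$ decrease with time and use the following inequality.

\begin{lemma}\label{l51}
There is $C_1$, depending only on $\lambda$, such that for $k\in[k_1/2,k_1]$ and both choices of sign,
\[
|Q_{\pm k}|-2\frac{\partial}{\partial k}\big(H_{\pm k}\big)\le C_1\big(1+\eta_k+\eta_{-k}+\eta_{\pm k}J_{\pm k}\big).
\]
\end{lemma}

\begin{proof}
Reversing the signs of $k$, $u$ and $g$ preserves $\eta_k$, $H_k$, $J_k$ and $|Q_k|$. It is therefore enough to treat the plus sign. First,
\begin{equation}\label{ele}
(1+\xi_+)\psi+(1+|\xi|+|\zeta|)e^\zeta\le C(1+J_k).
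\end{equation}
Only the term $|\xi|e^\zeta$ needs comment.
If $\xi\le0$, it is bounded because $\zeta\le\xi+1$.
If $\xi>0$, it is at most $\xi e^{\xi/2}$ when $\zeta\le\xi/2$, and at most $2\zeta e^\zeta$ otherwise.

Write $H_k=\eta_kG$ with $G=\phi(\xi)+\delta e^\zeta\ge1$, and note that $0<s'(k)\le2k$. We have
\[
\partial_kG=\frac{\xi\phi'(\xi)}{k}+\delta e^\zeta\Big(\frac\xi k+\frac{s'}{s}(\zeta-\xi)\Big),\qquad
\partial_k\eta_k=(u+s'\ell)\eta_k .
\]
Hence \eqref{ele} implies
\[
|\partial_kG|+G\log G+k\psi|1-a|+|F-s|\le C(1+J_k).
\]
With $Y=(|u|-2u-2s'\ell)_+$, it follows that
\begin{align*}
|Q_k|-2\partial_kH_k&\le\eta_kYG+C\eta_k(1+J_k)\\
&\le C\eta_ke^{kY/3}+C\eta_k(1+J_k).
\end{align*}
In the last step we used $yG\le G\log G+e^y$ with $y=kY/3$.

It remains to bound $\eta_ke^{kY/3}$. If $Y=0$, it equals $\eta_k$.
If $Y>0$ and $u\ge0$, then $\ell<0$ and $u+Y\le4k|\ell|$, so $\eta_ke^{kY/3}\le1$.
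If $u<0$, then $Y\le3|u|+4k\ell_-$, where $\ell_-=\max\{-\ell,0\}$. In this case
\[
\eta_ke^{kY/3}\le\max\{1,\rho^{1+s}\}\le1+\eta_{-k}.\qedhere
\]
\end{proof}

Define
\[
\sigma\triangleq\min\Big\{s\Big(\frac{k_1}2\Big),\frac{k_1}{40}\Big\},\qquad
\beta\triangleq\min\Big\{\frac{k_1}{4T},\frac1{32C_1(M+T)}\Big\},
\]
and, for an arbitrary $x_0\in\R$,
\[
\chi(x)\triangleq e^{-\beta|x-x_0|},\qquad
\Theta\triangleq\big(\rho^{1/2}+\rho^{1+\sigma}\big)e^{\sigma(|u|+|g|)} .
\]

\begin{lemma}\label{l52}
We have
\begin{equation}\label{mom}
\sup_{0\le t\le T'}\int\chi\,\Theta\,dx\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $k(t)=k_1-2\beta t\in[k_1/2,k_1]$ and $\mathcal H=H_{k(t)}+H_{-k(t)}$. Since $|\chi'|\le\beta\chi$, Proposition \ref{key} gives
\[
\frac{d}{dt}\int\chi\mathcal H\,dx\le\sum_\pm\int\chi\Big(\beta|Q_{\pm k}|-2\beta\frac{\partial}{\partial k}(H_{\pm k})-\frac{\eta_{\pm k}J_{\pm k}}{32\tau}\Big)dx .
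\]
By Lemma \ref{l51}, the bound $\tau\le M+T$ and the choice of $\beta$, the terms containing $J_{\pm k}$ have a nonpositive sum. Since $\eta_{\pm k}\le H_{\pm k}$,
\[
\frac{d}{dt}\int\chi\mathcal H\,dx\le C\int\chi(1+\mathcal H)\,dx .
\]
At $t=0$ we use $\phi(\xi)+e^\zeta\le C(1+e^\xi)$, together with $s(k_1)\le\lambda$ and $k_1\le\lambda/(1+\lambda)$. This gives
\[
\mathcal H\le C\rho^{1+s}\big(e^{k_1|u|}+e^{k_1|w|}\big)\le C+C\rho^{1+\lambda}\big(e^{\lambda|u|}+e^{\lambda|w|}\big).
\]
Thus \eqref{h1} and Gr\"onwall's inequality bound $\int\chi\mathcal H\,dx$.

By \eqref{prop},
\[
\mathcal H\ge\rho^{1+s}\max\big\{e^{k|u|},e^{k|u+g/2|}\big\}\ge\rho^{1+s}e^{k(|u|+|g|)/5}.
\]
For $p\in[\frac12,1+\sigma]$, the definition of $\sigma$ now gives
\[
\rho^pe^{\sigma(|u|+|g|)}\le\mathcal H^{p/(1+s)}\le1+\mathcal H,
\]
and \eqref{mom} follows.
\end{proof}

We return to fixed values of $k$. Set
\[
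k_2\triangleq\sigma/4,\qquad s_2\triangleq s(k_2),\qquad
\Xi\triangleq\rho^{2+s_2}e^{k_2|u|},\qquad N\triangleq|\ell|+|u|+|g| .
\]
For $|k|\le k_2$, each of $\phi(\xi)$, $\psi(\xi)$, $F(\xi)$, $e^\zeta$ is at most $Ce^{|k||g|}$. Also $s\le\sigma/2$ and $\sigma\le\frac12$. Therefore
\begin{equation}\label{tail}
(1+|u|)\eta_k\big(\phi+\psi+F+e^\zeta\big)+(1+|u|)^2\frac{\rho^2}{\eta_k}\le C\,\Theta\,e^{-\sigma N/2}.
\end{equation}

\begin{lemma}\label{l53}
For $|k|\le k_2$,
\begin{equation}\label{dis}
\int_0^{T'}\!\!\int\chi\big(\D_k+|Q_k|\big)dxdt+\int_0^{T'}\!\!\int\chi^2\,\Xi\,dxdt\le C .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{keyi}, \eqref{tail} and \eqref{one},
\[
H_k\le C\Theta,\qquad |Q_k|\le C\Theta+|k|\eta_k\psi|a|\le C\Theta+C(\Theta\D_k)^{1/2}.
\]
Testing the definition of $\D_k$ with $\chi$ gives
\[
\int_0^{T'}\!\!\int\chi\D_k\,dxdt\le\int\chi H_k(x,0)\,dx+\beta\int_0^{T'}\!\!\int\chi|Q_k|\,dxdt .
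\]
Young's inequality and \eqref{mom} now bound the first integral in \eqref{dis}.

For the second integral, let
\[
\Gamma(x,t)=\int_{-\infty}^x\chi\rho\,dy,\qquad \Gamma_1(x,t)=\int_{-\infty}^x\chi'\rho u\,dy .
\]
Both are bounded by \eqref{mom}, and $\Gamma_x=\chi\rho$, $\Gamma_t=\Gamma_1-\chi\rho u$. Testing with $\chi\Gamma$, we obtain
\begin{align*}
\int_0^{T'}\!\!\int\chi^2\rho\,(Q_k-uH_k)\,dxdt
={}&\Big[\int\chi\Gamma H_k\,dx\Big]_{t=0}^{t=T'}\\
&+\int_0^{T'}\!\!\int\big(\chi\Gamma\D_k-\chi\Gamma_1H_k-\chi'\Gamma Q_k\big)dxdt .
\end{align*}
The right side is bounded in absolute value by $C$. Since $a\le1$ and $F-s\ge\frac14$, definition \eqref{HQ} shows that
\[
\operatorname{sgn}(k)\,(Q_k-uH_k)\ge\tfrac18|k|\eta_k .
\]
Taking $k=k_2$ and $k=-k_2$ bounds the integral of $\chi^2\Xi$.
\end{proof}

\begin{lemma}\label{l54}
Suppose that $T^*=\infty$ for every $\ep$, and fix $k$ with $0<|k|\le k_2$. Then, as $\ep\to0$,
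\[
\mathcal R\triangleq|H_k-C_0\eta_k|+|Q_k-C_0q_k|+(1+|u|)\rho|a|\to0\quad\text{in }L^1_\loc(\R\times[0,\infty)).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $k$. Fix $L>0$. On the set $\{N>L\}$, the inequalities \eqref{keyi}, \eqref{tail} and $\tau\le C$ give
\[
\mathcal R\le Ce^{-\sigma L/2}\Theta+Ce^{-\sigma L/4}(\Theta\D_k)^{1/2}.
\]
On the set $\{N\le L\}$ we have $\tau\le C_L\ep$, $\eta_k\ge C_L^{-1}$ and $|\xi|+\zeta_+\le C_L$. There,
\[
\mathcal R\le C_L\big(|a|+|\xi|+|e^\zeta-1|\big)\le C_LJ_k^{1/2}\le C_L(\ep\D_k)^{1/2}.
\]
By \eqref{mom} and \eqref{dis},
\[
\int_0^T\!\!\int\chi\mathcal R\,dxdt\le Ce^{-\sigma L/4}+C_L\sqrt\ep .
\]
We let $\ep\to0$ and then $L\to\infty$.
\end{proof}

\section{Compactness results}

We now regard $\eta_k$, $q_k$ and $\Xi$ as functions of $(\ell,u)\in\R^2$. For a measure $\nu$ on $\R^2$ we write $\av{\Phi}=\int\Phi\,d\nu$.
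Since $1+s=(1-\theta_k^2)^{-1}$ and $k=\theta_k(1-\theta_k^2)^{-1}$, we have $(\eta_k,q_k)=(\eta^{\theta_k},q^{\theta_k})$, where
\begin{equation}\label{eth}
\eta^\theta\triangleq\exp\Big(\frac{\ell+\theta u}{1-\theta^2}\Big),\qquad q^\theta\triangleq(u+\theta)\eta^\theta .
\end{equation}
Formula \eqref{eth} makes sense for all $\theta\in\C\setminus\{\pm1\}$.

\subsection{Rigidity of the commutation relation}

\begin{proposition}\label{rig}
Let $I=(-\theta_*,\theta_*)$ with $0<\theta_*<1$. Let $\nu\ne0$ be a finite nonnegative Borel measure on $\R^2$ such that $\sup_{\theta\in I}(1+|u|)\eta^\theta\in L^2(\nu)$ and
\begin{equation}\label{com}
(\theta'-\theta)\av{\eta^\theta\eta^{\theta'}}=\av{\eta^\theta}\av{q^{\theta'}}-\av{\eta^{\theta'}}\av{q^\theta}\quad\text{for all }\theta,\theta'\in I .
\end{equation}
Then $\nu$ is a Dirac measure of mass one.
\end{proposition}

\begin{proof}
Norms in this proof are taken with respect to $\nu$, and constants may depend on $\nu$.

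\smallskip
\noindent\textit{Step 1. Analytic continuation.}
For $\theta\in I$ set
\[
h(\theta)=\av{q^\theta}/\av{\eta^\theta},\qquad f_\theta=\eta^\theta/\av{\eta^\theta}.
\]
Then \eqref{com} reads
\[
\frac{h(\theta')-h(\theta)}{\theta'-\theta}=\av{f_\theta f_{\theta'}} .
\]
The right side is a continuous positive semidefinite kernel. So $h\in C^1(I)$ and Lemma \ref{low} applies. With $\mu_0$ and $\mu$ from that lemma, define
\[
\Psi_\theta=\Big(\sqrt{\mu_0},\ \frac1{y-\theta}\Big)\in\C\oplus L^2(\mu),\qquad \theta\in\Omega\triangleq I\cup(\C\setminus\R).
\]
The map $\theta\mapsto\Psi_\theta$ is holomorphic on the connected open set $\Omega$.

The families $(\Psi_\theta)_{\theta\in I}$ and $(f_\theta)_{\theta\in I}$ have the same inner products. Hence $\Psi_\theta\mapsto f_\theta$ extends to a linear isometry from the closed span of the first family into $L^2(\nu)$.
Extend it by zero on the orthogonal complement, and call the resulting contraction $\mathcal V$.
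Then $f_\theta\triangleq\mathcal V\Psi_\theta$ is a holomorphic $L^2(\nu)$-valued extension to $\Omega$, and
\[
\|f_\theta\|_2\le\|\Psi_\theta\|\le C|\operatorname{Im}\theta|^{-1}\quad\text{for }|\theta|\le3,\ \theta\notin\R .
\]

For any disc $B\subset\R^2$, the map $\theta\mapsto f_\theta/\eta^\theta\in L^2(B,\nu)$ is holomorphic on $\Omega$.
On $I$ its values are constant functions, so the same holds on $\Omega$.
Letting $B$ increase to $\R^2$, we see that $f_\theta$ is a scalar multiple of $\eta^\theta$.
Likewise, the identity $\av{f_\theta}=1$ extends from $I$ to $\Omega$. Consequently, for all $\theta\notin\R$,
\begin{equation}\label{r1}
\eta^\theta\in L^2(\nu),\qquad\av{\eta^\theta}\ne0,
\end{equation}
and, if also $|\theta|\le3$,
\begin{equation}\label{r2}
\|\eta^\theta\|_2\le C|\operatorname{Im}\theta|^{-1}\|\eta^\theta\|_1 .
\end{equation}

\smallskip
\noindent\textit{Step 2. Exponential moments.}
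Put $X=(\ell+u)/4$, $Y=(\ell-u)/4$ and $\theta=(p-1)/(p+1)$. Then
\[
\eta^\theta=\exp\big((1+p)X+(1+p^{-1})Y\big),
\]
and $\theta$ is nonreal whenever $p$ is.

The set of $(c_1,c_2)\in\R^2$ with $e^{c_1X+c_2Y}\in L^1(\nu)$ is convex. Apply \eqref{r1} with $p=r+i$ and with $p^{-1}=r+i$. We find that this set contains
\[
\Big(1+r,\ 1+\frac r{1+r^2}\Big)\quad\text{and}\quad\Big(1+\frac r{1+r^2},\ 1+r\Big)\qquad\text{for all }r\in\R .
\]
No half-plane contains all these points, so the set is $\R^2$. Therefore
\[
A(p)\triangleq\big\langle\exp\big((1+p)X+(1+p^{-1})Y\big)\big\rangle
\]
is holomorphic on $\C\setminus\{0\}$. It has no zeros, by \eqref{r1} and because it is positive for real $p$.

\smallskip
\noindent\textit{Step 3. Growth of $A$.}
Let $p=r+i$ with $|r|\ge2$. Then $|\theta|\le3$ and $\operatorname{Im}\theta=2|p+1|^{-2}$, so \eqref{r2} gives $\|\eta^\theta\|_2\le Cr^2\|\eta^\theta\|_1$.
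By Step 2, $\nu\{|X|+|Y|>L\}\le Ce^{-2L}$ for $L>0$. Splitting the integral at this level, we get
\[
\|\eta^\theta\|_1\le Ce^{(1+|r|)L}+Ce^{-L}r^2\|\eta^\theta\|_1 .
\]
We take $L=2\log|r|+C'$ with $C'$ large, which yields $\|\eta^\theta\|_1\le\exp(C|r|^{3/2})$.

Since $e^{rX/2}\le|\eta^\theta|^{1/2}e^{|X|+|Y|}$, the Cauchy-Schwarz inequality bounds $\av{e^{rX/2}}$ by $\exp(C|r|^{3/2})$.
The choice $p^{-1}=r+i$ gives the same bound for $Y$. Thus
\[
\av{e^{r|X|}}+\av{e^{r|Y|}}\le\exp(Cr^{3/2})\quad\text{for }r\ge1,
\]
and one more use of the Cauchy-Schwarz inequality shows that
\begin{equation}\label{r3}
|A(p)|\le\exp\big(C|p|^{3/2}+C|p|^{-3/2}\big).
\end{equation}

\smallskip
\noindent\textit{Step 4. Identification of $\nu$.}
Since $A$ has no zeros, we can write
\[
A(p)=p^n\exp\big(P_+(p)+P_-(p^{-1})\big)
\]
with $n\in\mathbb Z$ and entire functions $P_\pm$.
By \eqref{r3} and the Borel-Carath\'eodory inequality, $P_\pm$ have degree at most one. Hence
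\[
A(p)=A_0\,p^n\exp(X_0p+Y_0p^{-1}),\qquad A_0\ne0 .
\]
The numbers $X_0$ and $Y_0$ are real because $A>0$ on $(0,\infty)$.
On the imaginary axis $|A|\le\av{e^{X+Y}}$, which forces $n=0$. Therefore
\[
\big\langle e^{X+Y}\exp\big(p(X-X_0)+p^{-1}(Y-Y_0)\big)\big\rangle=A_0\quad\text{for all }p\in\R\setminus\{0\}.
\]
Letting $p\to\pm\infty$ and using Fatou's lemma, we get $X=X_0$ $\nu$-a.e.
Letting $p\to0^\pm$, we get $Y=Y_0$ $\nu$-a.e.
So $\nu$ is concentrated at one point. By \eqref{com} its mass equals its own square, and is therefore one.
\end{proof}

\subsection{Strong convergence}

Set $k_*\triangleq k_2/4$. Call a continuous function $\Phi(\ell,u)$ \emph{admissible} if
\[
\Phi/(1+\Xi)\to0\quad\text{as }|\ell|+|u|\to\infty .
\]
The identity $\rho^p=\Xi^{p/(2+s_2)}\exp\big(-pk_2|u|/(2+s_2)\big)$ shows that $\rho^pe^{\kappa|u|}$ is admissible when $0<p<2+s_2$ and $\kappa<pk_2/3$.
Since $s(k_*)\le s_2/8$, it follows that
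\begin{equation}\label{adm}
\Big(\sup_{|k|\le k_*}(1+|u|)\eta_k\Big)^r\ \text{ is admissible for }1\le r\le2+\frac{s_2}2 .
\end{equation}
The functions $\rho$, $\rho u$, $\rho u^2$, $\eta^*$, $q^*$ and their squares are also admissible.

\begin{lemma}\label{l62}
Suppose that $T^*=\infty$ for every $\ep$. Every sequence $\ep\to0$ has a subsequence for which there is a measurable pair $(\rho,u)$, $\rho\ge0$, with the following property.
Whenever $\Phi$ and $\Phi^2$ are admissible,
\[
\Phi(\ell^\ep,u^\ep)\to\Phi(\log\rho,u)\quad\text{strongly in }L^2_\loc(\R\times[0,\infty)),
\]
where the limit is taken to be zero on $\{\rho=0\}$.
\end{lemma}

\begin{proof}
Along a subsequence, $(\ell^\ep,u^\ep)$ generates a Young measure $\nu_{x,t}$ on $\R^2$ of mass at most one \cite{Ba}. That is, $\Phi(\ell^\ep,u^\ep)\rightharpoonup\av\Phi$ weakly-$*$ in $L^\infty$ for every $\Phi\in C_c(\R^2)$.
By \eqref{dis} and monotone convergence, $\av\Xi$ is locally integrable.
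For any $\delta'>0$, an admissible function differs from a compactly supported one by at most $\delta'(1+\Xi)$.
Hence $\Phi(\ell^\ep,u^\ep)\rightharpoonup\av\Phi$ weakly in $L^1_\loc$ for every admissible $\Phi$.

Let $0<|k|\le k_*$. By \eqref{adm} and \eqref{dis}, the pair $(\eta_k^\ep,q_k^\ep)$ is bounded in $L^r_\loc$ for some $r>2$. Moreover,
\[
C_0\big(\partial_t\eta_k^\ep+\partial_xq_k^\ep\big)=-\D_k^\ep+\partial_t(C_0\eta_k^\ep-H_k^\ep)+\partial_x(C_0q_k^\ep-Q_k^\ep).
\]
On each bounded rectangle, $\D_k^\ep$ is bounded in $L^1$ by \eqref{dis}, and is therefore precompact in $W^{-1,1}$.
The other two terms tend to zero in $W^{-1,1}$ by Lemma \ref{l54}.

Lemma \ref{dc} now gives \eqref{com} for $\nu_{x,t}$ at almost every $(x,t)$, for all $\theta=\theta_k$ and $\theta'=\theta_{k'}$ with $k,k'$ rational, nonzero and in $(-k_*,k_*)$.
By \eqref{adm} and dominated convergence, \eqref{com} extends to the whole interval $(-\theta_{k_*},\theta_{k_*})$.
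By Proposition \ref{rig}, almost every $\nu_{x,t}$ is either zero or a Dirac measure of mass one.

In the first case we set $\rho=u=0$. In the second we let $(\log\rho,u)$ be the point carrying the mass.
In both cases $\av{\Phi^2}=\av\Phi^2$, which turns weak convergence into strong convergence.
\end{proof}

\section{Proofs of Theorems \ref{th1}--\ref{th3}}

\noindent\textbf{Proof of Theorem \ref{th1}.}
Suppose that $T^*<\infty$, and apply Section 5 with $T=T^*$.

Where $\rho\le1$, \eqref{eqs} and \eqref{one} give $D_t\ell\ge-1/\tau\ge-1/\ep$. Hence
\[
\rho\ge\min\{1,\inf\rho_0^\ep\}\,e^{-T^*/\ep}\quad\text{on }\R\times[0,T^*).
\]
By \eqref{mom}, the integral of $\rho+\rho|g|$ over any unit interval is at most $C$.
Each such interval therefore contains a point where $\rho\le C$, and \eqref{gm} gives $\mathcal M(\rho)\le C/\ep$ everywhere.
Since $\mathcal M(\rho)\to\infty$ as $\rho\to\infty$, the density is also bounded from above.
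This contradicts Lemma \ref{loc}, so $T^*=\infty$.

Take $\sigma_0=s_2$, which is at most $k_2/2$. The two integrands in \eqref{main} are at most $\Theta$ and $1+\Xi$, respectively. Thus \eqref{main} follows from \eqref{mom} and \eqref{dis}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th2}.}
By Theorem \ref{th1}, Lemmas \ref{l54} and \ref{l62} apply.
Along a subsequence, $\rho$, $\rho u$, $\rho u^2$, $\eta^*$, $q^*$, and $\eta_k$, $q_k$ for $|k|\le k_*$, all converge strongly in $L^2_\loc$.

The viscous stress $\ep\rho^\alpha u_x=\rho a$ tends to zero in $L^1_\loc$ by Lemma \ref{l54}. Together with \eqref{h3}, this gives the two identities of Definition \ref{def}.

Smooth solutions of \eqref{ns} satisfy
\[
\partial_t\eta^*+\partial_x(q^*-\rho au)=-\rho a^2/\tau\le0,
\]
and $\rho au\to0$ in $L^1_\loc$, again by Lemma \ref{l54}.
To pass to the limit at $t=0$, note that for any $\delta'>0$ the function $\eta^*$ differs from a function in $C_c(\R^2)$ by at most $\delta'(1+\rho^{1+\lambda}e^{\lambda|u|})$.
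A function in $C_c(\R^2)$, extended by zero to the vacuum, is a bounded continuous function of $(\rho,\rho u)$.
So \eqref{h1}, \eqref{h3} and Fatou's lemma imply
\[
\eta^*(\rho_0^\ep,u_0^\ep)\to\eta^*(\rho_0,u_0)\quad\text{in }L^1_\loc(\R).
\]
The energy inequality of Definition \ref{def} follows.

Finally, $\partial_tH_k^\ep+\partial_xQ_k^\ep\le0$ by Proposition \ref{key}. For $0<|k|\le k_*$, Lemma \ref{l54} gives $(H_k^\ep,Q_k^\ep)\to C_0(\eta_k,q_k)$ in $L^1_\loc$, which proves \eqref{eik}.
For $k=0$, \eqref{eik} is the conservation of mass. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th3}.}
Apply Theorem \ref{th2} to the data given by Proposition \ref{app} below. \qed

\section{Appendix: Approximation of the initial data}

\begin{proposition}\label{app}
Let $(\rho_0,u_0)$ satisfy \eqref{h0}. For all small $\ep$ there are smooth data $(\rho_0^\ep,u_0^\ep)$, with $\rho_0^\ep>0$ and constant outside a compact set, that satisfy \eqref{h1}, \eqref{h2} and \eqref{h3}.
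\end{proposition}

\begin{proof}
For $n\ge1$ let
\[
E_n=\{x:\ |x|\le n,\ n^{-1}\le\rho_0(x)\le n,\ |u_0(x)|\le n\}.
\]
Put $(\hat\rho_n,\hat u_n)=(\rho_0,u_0)$ on $E_n$ and $(\hat\rho_n,\hat u_n)=(n^{-1},0)$ elsewhere. Then
\[
\hat\rho_n^{1+\lambda}e^{\lambda|\hat u_n|}\le1+\rho_0^{1+\lambda}e^{\lambda|u_0|}.
\]
By dominated convergence, $(\hat\rho_n,\hat\rho_n\hat u_n)\to(\rho_0,\rho_0u_0)$ in $L^1_\loc$.

The pair $(\hat\rho_n,\hat u_n)$ is bounded and constant outside a compact set.
We may therefore mollify it at so small a scale that each of $\rho$, $\rho u$ and $\rho^{1+\lambda}e^{\lambda|u|}$ changes by at most $n^{-1}$ in $L^1(\R)$.
Call the result $(\rho_n,u_n)$. It is smooth, and $\rho_n\ge n^{-1}$.

For fixed $n$, the quantities $\tau$, $g$, $a$, $b$ formed from $(\rho_n,u_n)$ tend to zero uniformly as $\ep\to0$.
Choose a strictly decreasing sequence $\ep_n\to0$ such that all four are at most $\frac12$ in absolute value for $\ep\le\ep_n$. Define
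\[
(\rho_0^\ep,u_0^\ep)=(\rho_n,u_n)\quad\text{for }\ep_{n+1}<\ep\le\ep_n .
\]
Then \eqref{h2} and \eqref{h3} hold, and \eqref{h1} follows from $|w_0^\ep|\le|u_0^\ep|+\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} J. M. Ball, A version of the fundamental theorem for Young measures, in: \emph{PDEs and Continuum Models of Phase Transitions}, Lecture Notes in Phys. 344, Springer, 1989, 207--215.

\bibitem{BD} D. Bresch, B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, \emph{Comm. Math. Phys.} 238 (2003), 211--223.

\bibitem{BDZ} D. Bresch, B. Desjardins, E. Zatorska, Two-velocity hydrodynamics in fluid mechanics: Part II, \emph{J. Math. Pures Appl.} 104 (2015), 801--836.

\bibitem{BH} C. Burtea, B. Haspot, New effective pressure and existence of global strong solution for compressible Navier-Stokes equations with general viscosity coefficient in one dimension, \emph{Nonlinearity} 33 (2020), 2077--2105.

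\bibitem{CKV} G. Chen, M.-J. Kang, A. Vasseur, From Navier-Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

\bibitem{CP} G.-Q. Chen, M. Perepelitsa, Vanishing viscosity limit of the Navier-Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010), 1469--1504.

\bibitem{CDNP} P. Constantin, T. D. Drivas, H. Q. Nguyen, F. Pasqualotto, Compressible fluids and active potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 145--180.

\bibitem{CDM} S. Conti, G. Dolzmann, S. M\"uller, The div-curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011), 175--178.

\bibitem{DCL} X. Ding, G.-Q. Chen, P. Luo, Convergence of the Lax-Friedrichs scheme for isentropic gas dynamics (I), (II), \emph{Acta Math. Sci.} 5 (1985), 415--472.

\bibitem{Di} R. J. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, \emph{Comm. Math. Phys.} 91 (1983), 1--30.

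\bibitem{Do} W. F. Donoghue, \emph{Monotone Matrix Functions and Analytic Continuation}, Springer, 1974.

\bibitem{EEKO} S. Eo, N. Eun, M.-J. Kang, H. Oh, Stability of Riemann shocks for isothermal Euler by inviscid limits of global-in-time large Navier-Stokes flows, preprint, 2025.

\bibitem{GH} Y. Gu, X. Huang, Global spherically symmetric classical solutions for arbitrary large initial data of the multi-dimensional non-isentropic compressible Navier-Stokes equations, arXiv:2512.24799.

\bibitem{HL} D. Hoff, T.-P. Liu, The inviscid limit for the Navier-Stokes equations of compressible, isentropic flow with shock data, \emph{Indiana Univ. Math. J.} 38 (1989), 861--915.

\bibitem{HPWWZ} F. Huang, R. Pan, T. Wang, Y. Wang, X. Zhai, Vanishing viscosity limit for isentropic Navier-Stokes equations with density-dependent viscosity, arXiv:1009.3978.

\bibitem{HW} F. Huang, Z. Wang, Convergence of viscosity solutions for isothermal gas dynamics, \emph{SIAM J. Math. Anal.} 34 (2002), 595--610.

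\bibitem{HM} X. Huang, W. Meng, Global classical solutions for arbitrarily large radial data of the compressible Navier-Stokes equations with optimal Bresch-Desjardins viscosities, arXiv:2612.21301.

\bibitem{Ka} Ya. I. Kanel, On a model system of equations of one-dimensional gas motion, \emph{Differ. Uravn.} 4 (1968), 721--734.

\bibitem{KV} M.-J. Kang, A. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier-Stokes systems, \emph{Invent. Math.} 224 (2021), 55--146.

\bibitem{LS} P. G. LeFloch, V. Shelukhin, Symmetries and global solvability of the isothermal gas dynamics equations, \emph{Arch. Ration. Mech. Anal.} 175 (2005), 389--430.

\bibitem{LL} Q. Lei, Z. Liang, Finite-time vanishing of vacuum and large-time behavior of the multi-dimensional degenerate compressible Navier-Stokes equations with large spherically symmetric initial data, arXiv:2609.37860.

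\bibitem{LPS} P.-L. Lions, B. Perthame, P. E. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, \emph{Comm. Pure Appl. Math.} 49 (1996), 599--638.

\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, \emph{Comm. Math. Phys.} 163 (1994), 415--431.

\bibitem{Lo} K. L\"owner, \"Uber monotone Matrixfunktionen, \emph{Math. Z.} 38 (1934), 177--216.

\bibitem{MV} A. Mellet, A. Vasseur, Existence and uniqueness of global strong solutions for one-dimensional compressible Navier-Stokes equations, \emph{SIAM J. Math. Anal.} 39 (2008), 1344--1365.

\bibitem{Ni} T. Nishida, Global solution for an initial boundary value problem of a quasilinear hyperbolic system, \emph{Proc. Japan Acad.} 44 (1968), 642--646.

\bibitem{SS1} M. R. I. Schrecker, S. Schulz, Vanishing viscosity limit of the compressible Navier-Stokes equations with general pressure law, \emph{SIAM J. Math. Anal.} 51 (2019), 2168--2205.

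\bibitem{SS2} M. R. I. Schrecker, S. Schulz, Inviscid limit of the compressible Navier-Stokes equations for asymptotically isothermal pressure laws, \emph{J. Differential Equations} 269 (2020), 8640--8685.

\bibitem{Ta} L. Tartar, Compensated compactness and applications to partial differential equations, in: \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

\end{thebibliography}

\end{document}
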